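\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\bg}{\mathbf g}
\newcommand{\bR}{\mathbf R}
\newcommand{\ela}{\ell_{\alpha}}
\newcommand{\eps}{\epsilon}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tw}{\operatorname{tw}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thrm}{Theorem}

\title{Hyperbolic extensions of surface groups are $\CAT(-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Closed surface groups occur as normal subgroups of many word hyperbolic groups. We show that each such hyperbolic group acts properly and cocompactly on a $\CAT(-1)$ space. The space is the part of the Bers fiber space lying over a thickened Weil-Petersson convex hull. The curvature of a plane spanned by a base direction and a fiber direction is to leading order a Green's function integral, and the lower bound for the Green's function makes it negative. We close with three examples.
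\end{abstract}

\maketitle

\section{Introduction.}

Let $S$ be a closed orientable surface of genus at least two, $\T$ its Teichm\"uller space with the Weil-Petersson metric, and $\Mod=\operatorname{Out}(\pi_1S)$ the extended mapping class group. A subgroup $G$ of $\Mod$ determines an extension
\[
1\longrightarrow\pi_1S\longrightarrow\Gamma_G\longrightarrow G\longrightarrow1,
\]
with $\Gamma_G$ the preimage of $G$ in $\Aut(\pi_1S)$. The extension is word hyperbolic exactly when $G$ is convex cocompact \cite{FM,Ham}.

A question going back to Gromov \cite{Gro} asks whether a word hyperbolic group acts properly and cocompactly on a $\CAT(-1)$ space, or at least on a $\CAT(0)$ space. Surface group extensions are a natural test, since their hyperbolicity is proved by coarse arguments that supply no metric. For $G$ infinite cyclic the answer is given by Thurston's hyperbolization theorem \cite{Thu}. Mosher found hyperbolic extensions with $G$ free of higher rank \cite{Mos}. Manning, Mj and Sageev gave sufficient conditions for such a group to be cubulated, and so $\CAT(0)$, together with examples meeting the conditions \cite{MMS}. To our knowledge the $\CAT(0)$ question has been open for hyperbolic surface-by-free groups in general. We settle the $\CAT(-1)$ question for all $G$.

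Our curvature estimate is related to Wolpert's analysis of almost vanishing Weil-Petersson curvature \cite{W19}. In that work strict negativity is carried by the Green's function of $\Delta=-2(D-2)^{-1}$, for $D$ the hyperbolic Laplacian. Two deformations concentrated on different parts of a surface still interact, because the Green's function has a positive lower bound. The bound comes from an exponential-distance sum over the twisting families of arcs crossing collars. We apply the bound, on compact sets where positivity suffices, to the interaction of a deformation $\mu$ with the motion of a point $x$ on the surface. The pair spans a plane tangent to the Bers fiber space $\B$, the bundle of hyperbolic planes over $\T$. For a suitable metric the curvature of this plane is to leading order a negative multiple of $\Delta|\mu|^2(x)$. It is negative even where $\mu$ vanishes. It follows that $\B$ can be negatively curved over any compact part of moduli space.

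Two difficulties remain. The first is to find a convex subset of $\T$ on which $G$ acts cocompactly. Geodesics between points of an orbit stay in a thick part \cite{BMM}, but we need the full convex hull. The classical bounds for hulls \cite{And,Bow} assume a complete metric of pinched curvature, and they can fail without a lower curvature bound \cite{Anc}. We bound the hull with an exponential-distance sum over the orbit, and we keep it out of the thin part with the lengths of twisting families. The second difficulty is that the preimage in $\B$ of a convex set is not convex. The fibers are minimal surfaces, however, and so the boundary has only one significant concave direction. By a theorem of Alexander, Berg and Bishop \cite{ABB} this does no harm.

\begin{thrm}
A word hyperbolic group containing $\pi_1S$ as a normal subgroup acts properly and cocompactly by isometries on a $\CAT(-1)$ space. The space can be taken to be a contractible Riemannian manifold with boundary of dimension $2-3\chi(S)$.
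\end{thrm}

In particular every hyperbolic extension of $\pi_1S$ by a free group is $\CAT(-1)$. The last section describes the construction for three examples.

\section{Preliminaries.}

We write $d$ for Weil-Petersson distance and use the norm $\|\mu\|^2=\int|\mu|^2dA$ for harmonic Beltrami differentials. The metric has negative curvature, and the exponential map at any point is a diffeomorphism from its domain onto $\T$ \cite{W86,W87}. The usual comparisons follow. Distance is jointly convex, $\Hess d(\cdot,p)^2\ge2$, and $\exp_X^{-1}$ does not increase distances. Geodesic-length functions are convex, and the total length of a finite filling collection of curves is proper \cite{W87}. Curves are always simple, closed and essential.

There is a constant $L$ such that each $X\in\T$ has a pants decomposition $\PP$ of total length $\ell_{\PP}(X)\le L-1$ \cite{Bus}. We call $\PP$ a \emph{Bers decomposition} for $X$. The association is a quasi-isometry from $\T$ to the pants graph \cite{Br}, and so gives a coarsely Lipschitz map to the curve graph. There are constants $R_0$ and $a$ such that each set $\{\ell_{\PP}\le L\}$ has diameter at most $R_0$, and $\|\grad\ela\|\le a$ wherever $\ela\le L$ \cite{Br,W08}.

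The Hessian of length is controlled by an exponential-distance sum. Let $P_\alpha(x)$ be the sum of $e^{-2\operatorname{dist}(x,\tilde\alpha)}$ over the lifts $\tilde\alpha$ of the geodesic $\alpha$ to the hyperbolic plane. By \cite[Theorem 3.11]{W08}, $\Hess\ela(\mu,\mu)$ is at most a universal multiple of $\int P_\alpha|\mu|^2dA$. If $\ela\le L$, the lifts have disjoint collars of definite width. The points of the lifts nearest to $x$ are then centers of disjoint balls of definite radius, and $P_\alpha(x)$ is at most a fixed multiple of the convergent integral of $e^{-2\operatorname{dist}(x,\cdot)}$ over the plane. Hence there is a constant $C_1$ with
\begin{equation}\label{hess}
\Hess\ell_{\PP}\le2C_1\quad\text{on }\{\ell_{\PP}\le L\}.
\end{equation}

A finitely generated subgroup of $\Mod$ is convex cocompact exactly when its orbit map to the curve graph is a quasi-isometric embedding \cite{Ham,KL}. We write $d_\alpha$ for the distance between projections to the annulus about $\alpha$ \cite{MM}. The following facts are known.

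\begin{theorem}\label{cc}
Let $G$ be convex cocompact, $o\in\T$, $W=G\cdot o$, and let $\nu$ be a finite filling collection of curves.
\begin{enumerate}
\item There is a uniform bound for $d_\alpha(\phi\nu,\psi\nu)$, for all curves $\alpha$ and all $\phi,\psi\in G$.
\item The orbit map $G\to\T$ is a quasi-isometric embedding. For each $\lambda$ there is an $M(\lambda)$ such that $(\lambda,\lambda)$-quasi-geodesics with endpoints on $W$ stay within $M(\lambda)$ of $W$.
\end{enumerate}
\end{theorem}

The first statement holds for all proper subsurfaces \cite{KL}. The second then follows from the stability in the pants graph of paths with bounded projections \cite{Beh,BMM}.

A Riemannian manifold with boundary is given its intrinsic distance. We choose the sign of the second fundamental form $I\!I$ of the boundary so that a Euclidean ball has $I\!I>0$. A plane tangent to the boundary is \emph{concave} if $I\!I$ is negative semidefinite on it.

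\begin{theorem}\textup{\cite{ABB}}\label{abb}
A Riemannian manifold with boundary is locally $\CAT(\kappa)$ provided its sectional curvatures are at most $\kappa$, and the intrinsic sectional curvatures of the boundary are at most $\kappa$ on all concave planes.
\end{theorem}

\section{The operator $\Delta$ along a Weil-Petersson geodesic.}

The operator $\Delta=-2(D-2)^{-1}$ is given by integration against a positive Green's function $\mathbf G(x,x')$. For a harmonic Beltrami differential $\mu$ we set
\[
V_\mu=\Delta|\mu|^2 .
\]
This is a function on the surface, depending quadratically on $\mu$. Let $\sigma$ be the product of the small geodesic-lengths of the surface. Wolpert shows that $\mathbf G\ge C''\sigma^3$ and that the Weil-Petersson sectional curvatures are at most $-C^*\sigma^7$, with positive constants depending on $S$ \cite{W19}. We need the two bounds only on compact sets.

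\begin{theorem}\label{green}
For each compact subset of moduli space there is a $c_0>0$ such that, over the subset, $V_\mu(x)\ge c_0\|\mu\|^2$ for all $\mu$ and $x$, and the Weil-Petersson sectional curvatures are at most $-c_0$.
\end{theorem}

We next find the role of $V_\mu$ in the geodesic equation. The hyperbolic metrics on $S$ form a principal bundle over $\T$ for the group of diffeomorphisms isotopic to the identity \cite{Tro}. A tangent vector to the space of hyperbolic metrics splits orthogonally in $L^2$ as a Lie derivative plus a tensor that is trace free and divergence free. Call a path $g_t$ \emph{horizontal} if $\dot g=2h$ with $h$ trace free and divergence free. Such an $h$ is the real part of a holomorphic quadratic differential, and $\nabla h$ is totally symmetric. The endomorphism $H=g^{-1}h$ has eigenvalues $\pm|\mu|$, where $\mu$ is the harmonic Beltrami differential tangent to the path. Thus $H^2=|\mu|^2I$, and the area element does not depend on $t$.

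The following identity is a pointwise form of the second variation behind Wolf's formula for the Hessian of length \cite{Wlf}. We include a derivation.

\begin{proposition}\label{geod}
For a horizontal lift of a Weil-Petersson geodesic,
\[
\dot H+H^2+\nabla^2V_\mu=V_\mu I,
\]
where $\nabla^2$ is the Hessian on the surface, viewed as an endomorphism.
\end{proposition}

\begin{proof}
The endomorphism $\dot H=g^{-1}\dot h-2H^2$ is self-adjoint and trace free. By the orthogonal splitting, the lift minimizes $\iint\tr H^2\,dA\,dt$ among paths of hyperbolic metrics with the same endpoints. Vary the lift with $\delta g=2gJ$, where $J_t$ is trace free, divergence free and compactly supported in $t$. Then $\delta\,dA=0$ and $\delta H=\dot J+2[H,J]$. Since $\tr(H[H,J])=0$, we find $\iint\tr(\dot HJ)\,dA\,dt=0$. Thus at each time $\dot H$ is orthogonal to the trace free, divergence free tensors.

Because $\nabla h$ is symmetric, the derivative in $t$ of the Christoffel symbols is the tensor $\nabla_jH^k_i$. Its trace vanishes. Differentiating $\dv H=0$ therefore gives
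\[
(\dv\dot H)_j=H^i_k\nabla_jH^k_i=\nabla_j|\mu|^2 .
\]
Write $V=V_\mu$ and consider the trace free tensor $B=-\nabla^2V+\frac12(DV)I$. The curvature is $-1$, so $\dv\nabla^2V=\nabla DV-\nabla V$ and
\[
\dv B=-\tfrac12\nabla(D-2)V=\nabla|\mu|^2 .
\]
Integration by parts shows that $B$ is also orthogonal to the trace free, divergence free tensors. The difference $\dot H-B$ is such a tensor, and hence is zero. Substituting $\frac12DV=V-|\mu|^2$ completes the proof.
\end{proof}

\section{Exponential-distance sums and twisting families.}

We now construct the base of our space. In this section $G$ is convex cocompact and $o,W,\nu$ are as in Theorem \ref{cc}. Constants may depend on these data and on $S$. We first show that the distance from a remote point grows at a definite rate along the orbit.

\begin{proposition}\label{growth}
There is an $R_1\ge1$ with the following property. Suppose $r=d(X,W)\ge R_1$ and $p_0\in W$ is nearest to $X$. If $p\in W$ and $d(p_0,p)\ge R_1$, then
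\[
d(X,p)\ge r+d(p_0,p)/R_1 .
\]
\end{proposition}

\begin{proof}
Let $M=M(1)$ and take $R_1\ge10M+10$. Let $p_1$ be the point of the geodesic $[p_0,p]$ at distance $R_1$ from $p_0$. By convexity it is enough to show that $d(X,p_1)\ge r+1$.

Suppose not. Since $p_1$ is within $M$ of $W$, we have $r-M\le d(X,p_1)<r+1$. For $j=0,1$ let $x_j$ be the point of $[p_j,X]$ at distance $r-R_1/10$ from $X$. Consider the broken geodesic $p_0x_0x_1p_1$. Its middle segment lies in the ball of radius $r-R_1/10$ about $X$. So for each point of $[p_j,x_j]$, the nearest point of the middle segment is $x_j$. The union of two consecutive segments is therefore a $(3,0)$-quasi-geodesic. The outer segments are at distance at least $0.8R_1-1$, and the total length is at most $1.4R_1+2$. Hence the whole path is a $(3,0)$-quasi-geodesic. Its endpoints are within $M$ of $W$, while $d(x_0,W)=R_1/10$. For $R_1$ large this contradicts Theorem \ref{cc}.
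\end{proof}

The function $d(\cdot,W)^2$ is a minimum of convex functions and need not be convex. We replace the minimum by an exponential-distance sum.

\begin{proposition}\label{sum}
There is a constant $R$ such that $W$ lies in a closed convex subset of $\T$ contained in the $R$-neighborhood of $W$.
\end{proposition}

\begin{proof}
Set $T=4(R_1^2+1)$ and
\[
F(X)=-T\log\sum_{\phi\in G}e^{-d(X,\phi o)^2/T}.
\]
The number of $\phi$ with $d(o,\phi o)\le t$ grows at most exponentially in $t$. The sum thus converges locally uniformly. With $r$ and $p_0$ as above, we have $F\le r^2$. Choose $r_0\ge R_1$ so large that
\[
\sum_{d(o,\phi o)\ge R_1}d(o,\phi o)^2\exp\Big(-\frac{2r_0\,d(o,\phi o)}{R_1T}\Big)\le1 .
\]
Suppose $r\ge r_0$. By Proposition \ref{growth}, the term of an orbit point $p$ with $d(p_0,p)\ge R_1$ is at most
\[
e^{-r^2/T}\exp\Big(-\frac{2r_0\,d(p_0,p)}{R_1T}\Big).
\]
It follows that $F\ge r^2-C$ for a constant $C$.

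Consider a finite partial sum that includes the term of $p_0$. Its normalized terms define a probability measure on $W$, and the expectation satisfies $\mathbf E\,d(p_0,p)^2\le R_1^2+1$. Restrict $f_p=d(\cdot,p)^2$ to a unit speed geodesic through $X$. We have $f_p''\ge2$. Since $\grad f_p=-2\exp_X^{-1}p$, we also have $|f_p'-f_{p_0}'|\le2d(p_0,p)$. The function defined by the partial sum has second derivative
\[
\mathbf E f_p''-\frac1T\operatorname{Var}f_p'\ \ge\ 2-\frac{4(R_1^2+1)}T\ >\ 0 .
\]
Passing to the limit, $F$ is convex on geodesic segments in the region $r>r_0$. That region contains $\{F>r_0^2\}$. Therefore $\{F\le r_0^2\}$ is convex. It is closed and contains $W$, and on it $r^2\le r_0^2+C$.
\end{proof}

A bounded Weil-Petersson neighborhood of $W$ can contain surfaces with arbitrarily short geodesics. To exclude these from the hull we use twisting. Fix a curve $\alpha$ and a lift $\tilde\alpha$. For each curve $\gamma$ crossing $\alpha$, choose a lift $\tilde\gamma$ crossing $\tilde\alpha$. At $X\in\T$, let $s_\gamma$ be the signed distance along $\tilde\alpha$ from the projection of the left endpoint of $\tilde\gamma$ to the projection of the right endpoint. The \emph{twisting number} $\tw_\gamma=s_\gamma/\ela$ is a continuous function on $\T$.

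The order of endpoints on the circle at infinity does not depend on $X$. Consequently $\tw_\gamma-\tw_{\gamma'}$ is constant on $\T$ up to a universal additive error. Up to such an error its absolute value is $d_\alpha(\gamma,\gamma')$, and $n$ Dehn twists of $\gamma$ about $\alpha$ change it by $\pm n$ \cite{Min,MM}. The next estimates are standard; compare \cite{CRS,Min}. The second is the length estimate for a twisting family that underlies the Green's function bound of \cite{W19}.

\begin{proposition}\label{twist}
For each $L'$ there is a constant $C$ with the following properties.
\begin{enumerate}
\item If $\gamma$ crosses $\alpha$ and $\ell_\gamma\le L'$, then $\ela\ge1/C$ and $|\tw_\gamma|\le C$.
\item Suppose $\alpha\in\PP$ and $\ell_{\PP}\le L'$. Suppose $\gamma$ is disjoint from $\PP-\alpha$ and has the least positive intersection number $i\in\{1,2\}$ with $\alpha$. Then
\[
\big|\,\ell_\gamma/i-2\log^+(1/\ela)-\ela|\tw_\gamma|\,\big|\le C .
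\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the first case the collar lemma bounds $\ela$ from below. The lifts of $\gamma$ have disjoint collars of definite width. The line $\tilde\alpha$ meets the collar of $\tilde\gamma$ in a segment of length at least $|s_\gamma|-C$. The translates of this segment along $\tilde\alpha$ are disjoint, so $|s_\gamma|\le\ela+C$.

In the second case $\gamma$ crosses the collar of $\alpha$ exactly $i$ times and avoids the other collars. By right triangle trigonometry, the length of a crossing is the collar width plus $|s_\gamma|$, with a bounded error. The width is $2\log^+(1/\ela)$ with a bounded error. The remaining arcs are simple geodesic arcs in pairs of pants with bounded boundary lengths and with the collars removed. Their lengths are bounded.
\end{proof}

\begin{theorem}\label{hull}
A convex cocompact group $G$ acts cocompactly on a nonempty closed Weil-Petersson convex subset $K$ of $\T$.
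\end{theorem}

\begin{proof}
For a nonempty finite set $Z\subset W$, let $K_Z$ be the smallest closed convex subset of $\T$ containing $Z$. It is compact, since it lies in a sublevel set for the length of a filling collection. By Proposition \ref{sum} it lies within $R$ of $W$. We claim that the systole on $K_Z$ has a positive lower bound independent of $Z$.

The claim implies the theorem. The union of the $K_Z$ is convex and invariant. Each of its points is joined to $W$ by a geodesic of length at most $R$ that stays in a fixed thick part. On the thick part the Weil-Petersson metric is comparable to the Teichm\"uller metric, which is proper. The closure $K$ of the union is therefore compact modulo $G$.

To prove the claim, suppose $X_0\in K_Z$ and $\ela(X_0)\le1$. After translating by $G$, we may assume $d(X_0,o)\le R$. Choose $\beta\in\nu$ crossing $\alpha$ and write $\tw=\tw_\beta$. The constants below do not depend on $Z$, $X_0$ or $\alpha$. Define
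\[
u(X)=\inf_{Y\in\T}\big(\ela(Y)+a\,d(X,Y)\big),\qquad b=2\log^+(1/\ela)+u\,|\tw| .
\]
The function $u$ is nonnegative, convex and $a$-Lipschitz. By the convexity of $\ela$ and the choice of $a$, it equals $\ela$ wherever $\ela\le L$. It suffices to bound $b(X_0)$. We do so with a maximum principle.

We begin with the boundary values. At an orbit point $\phi o$ some curve of $\phi\nu$ crosses $\alpha$, and this curve has bounded length. By Theorem \ref{cc} and Proposition \ref{twist}, both $1/\ela$ and $|\tw|$ are bounded on $W$.

Next let $X\in K_Z$, choose $\phi o$ within $R$ of $X$, and let $\delta$ belong to a Bers decomposition for $X$. In the curve graph, $\delta$ is at bounded distance from $\phi\nu$, and $\alpha$ is at bounded distance from $\nu$. The orbit of $G$ in the curve graph is quasi-isometrically embedded. So there is a constant $\rho\ge R+R_0$ such that, if $d(X,o)\ge\rho-R_0$, then $\delta$ is joined to $\phi\nu$ by a path of bounded length all of whose vertices cross $\alpha$. In that case $d_\alpha(\delta,\phi\nu)$ is bounded, and hence so is $d_\alpha(\delta,\beta)$. Proposition \ref{twist} again bounds $1/\ela$ and $|\tw|$ at $X$.

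Let $N$ be the intersection of $K_Z$ with the closed ball of radius $\rho$ about $o$. On that ball $u\le1+a(\rho+R)$. We have shown that $b$ is bounded at the points of $N$ that belong to $Z$ or satisfy $d(\cdot,o)\ge\rho-R_0$.

We next approximate $b$ locally by a convex function. Let $X\in N$ with $d(X,o)<\rho-R_0$, let $\PP$ be a Bers decomposition for $X$, and set
\[
U=\{\ell_{\PP}\le\ell_{\PP}(X)+1\}.
\]
The set $U$ is convex and lies in the ball of radius $\rho$ about $o$. There is a convex function $f$ on $\T$ such that
\begin{equation}\label{approx}
|f-b|\le C_2\quad\text{on }U,
\end{equation}
for a constant $C_2\ge1$. There are two cases. If $\alpha\in\PP$, then $u=\ela$ on $U$. By applying Dehn twists about $\alpha$, choose a curve $\gamma$ as in the second part of Proposition \ref{twist} with $\tw_\gamma-\tw$ bounded. We take $f=\ell_\gamma/i$. If $\alpha\notin\PP$, then some $\delta\in\PP$ crosses $\alpha$. On $U$ the functions $1/\ela$ and $\tw_\delta$ are bounded, and so $\tw-\tw(X)$ is bounded. We take $f=|\tw(X)|\,u$.

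Now set $\Lambda=3C_1C_2$ and let $X$ be a maximum point on $N$ of
\[
\Psi=b+\Lambda\,d(\cdot,o)^2 .
\]
If $d(X,o)\ge\rho-R_0$, then $\Psi(X)$ is bounded. Otherwise take $\PP$, $U$ and $f$ as above. By (\ref{hess}) the function
\[
\varphi=f+\Lambda\big(d(\cdot,o)^2-\ell_{\PP}/C_1\big)
\]
is convex on $U$. Let $m$ be its maximum on the compact set $(K_Z\cap\partial U)\cup(Z\cap U)$. This set is nonempty because $K_Z$ is connected.

Remove from $K_Z$ the points of $U$ at which $\varphi>m$. The remaining set is closed and contains $Z$. It is also convex. Indeed, a geodesic joining two of its points meets $U$ in an interval, possibly empty, and $\varphi\le m$ at the ends of the interval. By the minimality of $K_Z$, no point has been removed. Hence $\varphi(X)\le\varphi(X')$ for some $X'$ in $K_Z\cap\partial U$ or in $Z\cap U$. In either case $X'\in N$.

If $X'\in\partial U$, then $\ell_{\PP}(X')=\ell_{\PP}(X)+1$, and (\ref{approx}) gives
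\[
\Psi(X')\ge\Psi(X)+\Lambda/C_1-2C_2>\Psi(X).
\]
This is impossible. Thus $X'\in Z$, and $\Psi(X)\le\Psi(X')+2C_2+\Lambda L/C_1$ is bounded. Since $b(X_0)\le\Psi(X)$, the claim follows.
\end{proof}

We need a base with smooth boundary, and approximate convexity will be enough.

\begin{corollary}\label{base}
There is a $G$-invariant closed set $K'\subset\T$, compact modulo $G$, with the following property. For each $\eta>0$, the set $K'$ contains a contractible $G$-invariant closed domain $Q$ with smooth boundary. The domain has a smooth invariant defining function $f$, increasing outward, with $\frac12\le\|df\|\le2$ and $\Hess f\ge-\eta$ on $\partial Q$.
\end{corollary}

\begin{proof}
For small $r_1$, the closed $3r_1$-neighborhood $K'$ of $K$ is compact modulo $G$. The function $f_0=d(\cdot,K)$ is convex, and on $K'-K$ it is $C^1$ with unit gradient. Apply Riemannian convolution with a radial kernel of small support. This commutes with isometries. On $\{f_0\le2r_1\}$ it gives a smooth invariant $f$, uniformly close to $f_0$, with $\Hess f\ge-\eta$ \cite{GW}. The approximation is $C^1$ close where $f_0\ge r_1/2$. Set $Q=\{f_0\le2r_1,\ f\le r_1\}$. Where $f_0\ge r_1/2$, the function $f$ increases along the geodesics that realize the distance to $K$. So $Q$ deformation retracts along these geodesics onto the convex set $K$.
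\end{proof}

\section{Analyzing the curvature of the Bers fiber space.}

The Bers fiber space $\pi:\B\to\T$ has for its fiber over $X$ the universal cover of $X$, with the hyperbolic metric. The group $\Aut(\pi_1S)$ acts properly on $\B$, covering the action of $\Mod$ on $\T$. The subgroup $\pi_1S$ acts on each fiber by deck transformations. Following a fixed point of the universal cover of $S$ along horizontal paths of metrics defines an invariant horizontal distribution on $\B$.

Consider a tangent vector to $\B$ at a point $x$, with vertical part $v$ and projection $\mu$. For $\eps>0$ we define its square length to be
\[
\bg_\eps=|v|^2+2V_\mu(x)+\eps^{-2}\|\mu\|^2 .
\]
The metric is invariant under $\Aut(\pi_1S)$. The first two terms come from the curvature form of the vertical line bundle, computed in \cite{W86}. Metrics on families of Riemann surfaces are studied for their holomorphic bisectional curvature in \cite{TY}. Here we need all real sectional curvatures.

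We introduce coordinates adapted to small $\eps$. Fix $X\in\T$ and Weil-Petersson normal coordinates $t^i$ at $X$, with metric coefficients $\gamma_{ij}(t)$. Trivialize $\B$ by horizontal transport along the rays from $X$. The fibers then carry metrics $g_t$, and each ray gives a horizontal path of metrics. Write $2h_i$ for $\partial g_t/\partial t^i$ at $t=0$. The horizontal lift of $\partial/\partial t^i$ is $\partial/\partial t^i-N_i$, where the vertical fields $N_i(x,t)$ satisfy $t^iN_i=0$ and vanish at $t=0$. Substituting $t=\eps y$ gives
\begin{equation}\label{metric}
\bg_\eps=\big|dx+\eps N_i\,dy^i\big|^2_{g_{\eps y}}+\big(\gamma_{ij}+2\eps^2V_{ij}\big)dy^idy^j .
\end{equation}
Here $V_{ij}$ are the coefficients of the quadratic form $V_\mu$, and all coefficients are evaluated at $(x,\eps y)$. The expression is smooth in $\eps$ through $\eps=0$, and
\begin{equation}\label{first}
\bg_\eps=g_0+|dy|^2+2\eps\,y^ih_i+O(\eps^2).
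\end{equation}
All remainders, together with their derivatives, are uniform when $X$ lies over a compact subset of moduli space.

We compute at $y=0$, and identify horizontal vectors with tangent vectors to $\T$ by matching $\partial/\partial y^i$ with $\partial/\partial t^i$. Use indices $a,b$ for vertical directions and $i,j,k$ for horizontal directions. By (\ref{first}),
\begin{equation}\label{conn}
\begin{gathered}
(\nabla_{\partial_a}\partial_b)^{\mathrm{hor}}=-\eps\sum_kh_k(\partial_a,\partial_b)\,\partial_k+O(\eps^2),\\
(\nabla_{\partial_a}\partial_j)^{\mathrm{hor}}=O(\eps^2),\qquad\nabla_{\partial_i}\partial_j=O(\eps^2).
\end{gathered}
\end{equation}

\begin{proposition}\label{curv}
For each compact subset of moduli space there is a $c>0$ such that, for all small $\eps$, the sectional curvatures of $\bg_\eps$ over the subset are at most $-c\,\eps^2$.
\end{proposition}

\begin{proof}
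The expression (\ref{metric}) is unchanged when both $\eps$ and $y$ change sign. So at $y=0$, a curvature component is even or odd in $\eps$ according as it has an even or odd number of horizontal indices.

We first check that the odd components are $O(\eps^3)$. For one horizontal index we apply the Codazzi equation to the fiber. By (\ref{conn}) the coefficient of $\eps$ is, up to sign, $\nabla_ah_{k,bc}-\nabla_bh_{k,ac}$. This vanishes because $\nabla h_k$ is symmetric. For three horizontal indices we apply the Codazzi equation to the slice on which $x$ is constant. By (\ref{first}) the slice is totally geodesic to first order in $\eps$, and again the coefficient of $\eps$ vanishes.

Let $\bR_\eps(\xi)$ denote the curvature form evaluated on a decomposable bivector $\xi$, with the sign of sectional curvature. Take $\xi$ of unit length for the product metric $g_0+|dy|^2$, and let $\xi_0$ be its purely vertical component. We have shown that
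\begin{equation}\label{expand}
\bR_\eps(\xi)=-|\xi_0|^2+\eps^2q(\xi)+O(\eps^3),
\end{equation}
for a quadratic form $q$ depending continuously on the point.

We evaluate $q$ when $\xi_0=0$. The plane then contains a horizontal unit vector $Y$. Write $\xi=(v+Y')\wedge Y$, with $v$ vertical and $Y'$ horizontal. The cross term between $v\wedge Y$ and $Y'\wedge Y$ has three horizontal indices. Thus $q(\xi)=q(v\wedge Y)+q(Y'\wedge Y)$.

The slice on which $x$ is constant has metric $\gamma_{ij}(\eps y)+2\eps^2V_{ij}(x,0)+O(\eps^3)$ and second fundamental form $O(\eps^2)$. By the Gauss equation, $q(Y'\wedge Y)$ is the Weil-Petersson curvature form evaluated on $Y'\wedge Y$.

For the other term, consider the three-manifold lying over the geodesic with tangent $Y$. Since $t^iN_i=0$, its metric is
\[
g_{\eps yY}+n^2dy^2,\qquad n=(1+2\eps^2V_Y)^{1/2}=1+\eps^2V_Y+O(\eps^4),
\]
where $y$ is now a single variable. The fibers have shape operator $A=\eps H/n$, with $H$ as in Section 3. By the Riccati equation and Proposition \ref{geod}, the intrinsic curvature on $v\wedge\partial_y/n$ is
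\begin{align*}
-\big\langle(n^{-1}\partial_yA+A^2+n^{-1}\nabla^2n)v,v\big\rangle
&=-\eps^2\big\langle(\dot H+H^2+\nabla^2V_Y)v,v\big\rangle+O(\eps^4)\\
&=-\eps^2V_Y(x)|v|^2+O(\eps^4).
\end{align*}
By (\ref{conn}), the second fundamental form of the three-manifold is $O(\eps)$ on $(v,v)$, and $O(\eps^2)$ on $(v,Y)$ and $(Y,Y)$. The Gauss equation changes the curvature by $O(\eps^3)$. Therefore
\[
q(v\wedge Y)=-V_Y(x)|v|^2 .
\]

Theorem \ref{green} now gives $q(\xi)\le-c_0(|v|^2+|Y'\wedge Y|^2)=-c_0$ whenever $\xi_0=0$. By compactness there is a $\theta>0$ such that $q(\xi)\le-c_0/2$ whenever $|\xi_0|\le\theta$. When $|\xi_0|\ge\theta$, the first term of (\ref{expand}) dominates for small $\eps$. The conclusion follows with $c=c_0/4$.
\end{proof}

It remains to treat the boundary.

\begin{theorem}\label{main}
Let $G\subset\Mod$ be convex cocompact. For suitable $\eta$ and $\eps$, and $Q$ as in Corollary \ref{base}, the manifold $E=\pi^{-1}(Q)$ with a multiple of the metric $\bg_\eps$ is $\CAT(-1)$. The group $\Gamma_G$ acts on $E$ properly and cocompactly by isometries.
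\end{theorem}

\begin{proof}
Let $c$ be the constant of Proposition \ref{curv} for the image of $K'$ in moduli space. The constants $C$ below depend on $K'$, but not on $\eta\le1$ or $\eps$.

Use the coordinates (\ref{metric}) at a point of $\partial Q$. The boundary of $E$ is a level set of $\tilde f=\eps^{-1}f(\eps y)$, and $\|d\tilde f\|=\|df\|+O(\eps^2)$. From (\ref{conn}) we find
\[
\Hess\tilde f=\eps\,\big(h_{\grad f}\oplus\Hess f\big)+O(\eps^2),
\]
where $h_{\grad f}=\sum_k(\partial f/\partial t^k)h_k$ acts on vertical vectors and $\Hess f$ on horizontal vectors. The second fundamental form $I\!I$ of $\partial E$ is the restriction of $\Hess\tilde f/\|d\tilde f\|$. In particular $I\!I\ge-C\eps$.

Let $\Pi$ be a concave plane tangent to $\partial E$, and let $-\lambda_1\le-\lambda_2\le0$ be the eigenvalues of $I\!I$ on $\Pi$. Then $\lambda_1\le C\eps$. The form $h_{\grad f}$ is trace free on the two-dimensional vertical space, so it is nonnegative on some vertical line. Requiring the vertical part of a vector to lie on this line is one linear condition. Hence $\Pi$ contains a unit vector satisfying the condition, and on this vector $I\!I\ge-C(\eta\eps+\eps^2)$. It follows that $\lambda_2\le C(\eta\eps+\eps^2)$. By the Gauss equation, the intrinsic curvature of $\partial E$ on $\Pi$ is at most
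\[
-c\,\eps^2+\lambda_1\lambda_2\ \le\ -\big(c-C^2(\eta+\eps)\big)\eps^2 .
\]
Choose $\eta$ and then $\eps$ so small that this is at most $\kappa=-c\,\eps^2/2$. By Proposition \ref{curv} and Theorem \ref{abb}, the space $E$ is locally $\CAT(\kappa)$.

The group $\Gamma_G$ acts properly on $E$. The action is cocompact because $Q/G$ and $S$ are compact. In particular $E$ is complete. It is contractible, being a bundle of planes over the contractible space $Q$. By the Cartan--Hadamard theorem \cite[II.4.1]{BH}, $E$ is $\CAT(\kappa)$. Rescaling gives $\kappa=-1$.
\end{proof}

\begin{proof}[Proof of the Theorem of the Introduction]
Let $\Gamma$ be word hyperbolic with normal subgroup $\pi_1S$. Farb and Mosher show that the homomorphism $\Gamma/\pi_1S\to\Mod$ has finite kernel and convex cocompact image $G$ \cite{FM}. Conjugation therefore maps $\Gamma$ onto $\Gamma_G$ with finite kernel. By Theorem \ref{main}, $\Gamma$ acts properly and cocompactly on $E$. The dimension of $E$ is $\dim\T+2=2-3\chi(S)$.
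\end{proof}

A group acting properly and cocompactly on a $\CAT(-1)$ space is word hyperbolic. We thus have a characterization.

\begin{corollary}
A subgroup $G$ of $\Mod$ is convex cocompact if and only if $\Gamma_G$ acts properly and cocompactly on a $\CAT(-1)$ space.
\end{corollary}

\section{Three examples.}

\emph{A mapping torus.} Let $G$ be generated by a pseudo-Anosov class. The class translates a Weil-Petersson geodesic \cite{DW}, and no thickening of this axis is needed. The part of $\B$ over the axis covers the mapping torus, with metric
\[
g_t+(\eps^{-2}+2\Delta|\mu_t|^2)\,dt^2 .
\]
The proof of Proposition \ref{curv} applies with a one-dimensional base. For small $\eps$ the metric has negative sectional curvature. Since $H$ is trace free, every fiber is a minimal surface. Thurston's theorem is not used.

\emph{A free group.} Let $G$ be free and convex cocompact, for instance one of the groups generated by high powers of pseudo-Anosov classes in \cite{Mos}. Then $\Gamma_G$ is torsion free, and $E/\Gamma_G$ is a compact locally $\CAT(-1)$ manifold that fibers over $Q/G$ with fiber $S$. Its boundary is not convex, since $h_{\grad f}$ has a negative eigenvalue at all but finitely many points of each boundary fiber. Theorem \ref{abb} is therefore an essential part of the argument. The construction does not provide a cubulation.

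\emph{A surface bundle over a surface.} Consider an $S$-bundle over a closed hyperbolic surface. If its fundamental group is word hyperbolic, then the bundle is homotopy equivalent to the compact locally $\CAT(-1)$ manifold $E/\Gamma_G$. For these groups word hyperbolicity and the $\CAT(-1)$ property are therefore the same condition. Our argument does not address the existence of such bundles, nor whether the four-manifold itself would carry a Riemannian metric of negative curvature.

\end{document}
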